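\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\WF}{WF}

\title{Polynomial resolvent bounds for almost every sound-soft obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

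\begin{abstract}
We study high-frequency scattering by a sound-soft obstacle in dimension $d\ge2$, without any assumption on its trapped rays. In this generality the cut-off resolvent can grow exponentially with the wave number, and waves may decay only logarithmically in time. We prove that such behavior is exceptional in every sufficiently high, finite smoothness class: for almost every obstacle of class $C^m$, the cut-off resolvent is polynomially bounded at all high frequencies. Consequently, resonances approach the real axis at most polynomially fast, and in odd dimensions smooth waves decay locally faster than any power of time. The main step is a polynomial lower bound for the normal derivatives of the Dirichlet eigenfunctions of almost every bounded domain, on any open part of its boundary. It is obtained by testing their domain derivatives against beams that follow billiard trajectories.
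\end{abstract}

{\small\noindent
Mathematics subject classifications (MSC2020): 35P25, 35B34, 35J05, 35R60\\
Short title: Resolvent bounds for almost every obstacle}

\section{Introduction}
The growth of the Helmholtz solution operator with the frequency governs the lifetime of resonant states, the decay of waves and the stability of numerical methods. It depends on the way in which the scatterer traps rays. For smooth nontrapping obstacles the cut-off resolvent is $O(k^{-1})$ at wave number $k$, by classical work of Morawetz, Vainberg, Melrose and Sj\"ostrand (see \cite{DZ}). Polynomial bounds are also known for special trapping geometries, such as suitable unions of convex bodies \cite{Ika} and obstacles with parallel walls \cite{CSGS}. For an arbitrary smooth obstacle, Burq \cite{Burq} proved the bound $\rme^{Ck}$ and deduced logarithmic decay of the local energy. Exponential growth does occur, for example for elliptic cavities \cite{BCGLL}. Moreover, a nonresonant elliptic periodic ray of a $C^\infty$ obstacle carries quasimodes that exclude every polynomial bound \cite{Ral,CP}.

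In this paper we ask what happens for a typical obstacle of finite smoothness. Let $D\subset\R^d$, $d\ge2$, be a bounded open set of class $C^m$ whose exterior $D^+=\R^d\setminus\overline D$ is connected. For $k>0$ and compactly supported $f\in L^2(D^+)$, let $u=\mathcal R(k)f$ be the outgoing solution of
\begin{equation}\label{eq:helm}
-\Delta u-k^2u=f\quad\text{in }D^+,\qquad u=0\quad\text{on }\partial D .
\end{equation}
We show that, if $m\ge300d^2$, then almost every such obstacle satisfies
\begin{equation}\label{eq:main}
\|\chi\mathcal R(k)\chi\|_{L^2(D^+)\leftarrow L^2(D^+)}\le Ck^{N}\qquad\text{for all }k\ge1 .
\end{equation}
Here $\chi\in C_c^\infty(\R^d)$ is arbitrary, and $C$ and $N$ depend on $D$ and $\chi$. The words ``almost every'' refer to a small random perturbation of an arbitrary $C^m$ boundary, which is drawn once and does not depend on $k$. In particular, obstacles satisfying \eqref{eq:main} are dense in the $C^m$ topology, also among those that have stable trapped rays or cavities which no ray from infinity can reach.

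The closest earlier result is due to Lafontaine, Spence and Wunsch \cite{LSW}. They fix an arbitrary scatterer and prove a polynomial bound outside a set of frequencies of small measure; see \cite{CS} for recent wavenumber-explicit estimates for general compact obstacles. The excluded frequencies are those near narrow resonances, so this approach gives no lower bound for resonance widths and no decay rate. In \eqref{eq:main} no frequency is excluded. To our knowledge, no polynomial bound at all frequencies was known even for a dense set of obstacles.

The mechanism is that a typical $C^m$ boundary scatters a polynomially small part of a wave into non-specular directions, and finitely many such events lead out of any trap. To prove this, we pass to a bounded domain and consider an eigenfunction whose normal derivative is very small on a part of the boundary. Almost surely, its domain derivative is then very small there as well. The domain derivative is a wave emitted from the perturbed boundary points, and pairing it with beams shows that the eigenfunction is small on most of a further part of the boundary. Poincar\'e recurrence spreads this property over the whole boundary, which leads to a contradiction. The main difficulty is that neighboring eigenfunctions can cancel the emitted wave. We overcome it by bounding their number and counting dimensions.

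Several ingredients have predecessors. Turning bound states into resonances by a deformation goes back to Fermi's golden rule, see \cite{PS}. The splitting of individual multiple eigenvalues is classical \cite{Mic,Uhl}. Hassell \cite{Has} used Hadamard's formula to exclude eigenvalue clusters for almost every stadium, and clusters of random Schr\"odinger operators are split quantitatively in \cite{DE}. Generic properties of reflecting rays are studied in \cite{PSt}.

Section~2 introduces the random boundaries and the variation formulas. Section~3 contains the probabilistic part of the argument, Propositions~\ref{prop:cluster}, \ref{prop:small} and~\ref{prop:distinct}. Beams are constructed in Section~4. In Section~5 we combine these results and obtain the eigenfunction bound, Theorem~\ref{th:eig}. The last section proves \eqref{eq:main} in Theorem~\ref{th:main} and derives the consequences for resonances and for the wave equation.

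\section{Random boundaries and frequency dependent estimates}
Throughout, $d\ge2$, $n=d-1$, and $m\ge300d^2$ is an integer.

\subsection{The random model}\label{sec:model}
Let $\Omega_0\subset\R^d$ be a bounded open set with $C^\infty$ boundary $\Gamma_0$ and exterior unit normal $\bn$. Choose $r_0>0$ such that $(y,t)\mapsto y+t\bn(y)$ is a diffeomorphism from $\Gamma_0\times(-4r_0,4r_0)$ onto its image. Let $\chi_*\in C_c^\infty(-4r_0,4r_0)$ equal $1$ near $0$, with $r_0|\chi_*'|\le1/2$. For $h\in C^m(\Gamma_0)$ with $\|h\|_\infty<r_0$, the formula
\[
\Phi_h(y+t\bn(y))=y+\bigl(t+\chi_*(t)h(y)\bigr)\bn(y),
\]
extended by the identity, defines a $C^m$ diffeomorphism of $\R^d$. Every bounded $C^m$ open set has the form $\Phi_h(\Omega_0)$ for suitable $\Omega_0$ and $h$, as one sees by smoothing its boundary.

Let $(e_i)_{i\ge1}$ be a real orthonormal basis of $L^2(\Gamma_0)$ with $-\Delta_{\Gamma_0}e_i=\mu_i^2e_i$ and $0\le\mu_1\le\mu_2\le\dots$. Weyl's law and Sobolev embedding give $1+\mu_i\asymp i^{1/n}$ and $\|e_i\|_{C^s}\le C_s(1+\mu_i)^{s+d}$. Fix $h_0\in C^m(\Gamma_0)$ and positive numbers $a_i$ with
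\begin{equation}\label{eq:amp}
a_i\asymp(1+\mu_i)^{-m-3d},\qquad \|h_0\|_\infty+2\sum_ia_i\|e_i\|_\infty<r_0 .
\end{equation}
With independent $\omega_i$, uniformly distributed on $[-1,1]$, we set
\begin{equation}\label{eq:model}
h=h_0+\sum_i\omega_ia_ie_i,\qquad\Omega=\Phi_h(\Omega_0),\qquad\Gamma=\partial\Omega .
\end{equation}
The series converges absolutely in $C^m$. A property holds for \emph{almost every} $C^m$ domain if it holds almost surely for every choice of these data. This is a local form of prevalence \cite{HSY}. It implies density, since $\|h-h_0\|_{C^m}$ is arbitrarily small with positive probability.

\begin{rem}[Conventions]
In Sections 2--5 the set $\Omega_0$ is connected. We identify functions on $\Gamma$ and on $\Gamma_0$ through $\Phi_h$, and $\nu$ is the exterior unit normal of $\Omega$. In Sections 2 and 3, constants are uniform for $|\omega_i|\le2$. Later they may depend on the realization.
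\end{rem}

\subsection{Eigenfunctions and their domain derivatives}
Let $\lambda_j=k_j^2$ be the Dirichlet eigenvalues of $\Omega$, in increasing order and repeated according to multiplicity. Let $\phi_j$ be real orthonormal eigenfunctions and put $\psi_j=\partial_\nu\phi_j$. The min-max principle gives $k_j\asymp j^{1/d}$. If $u$ is a combination of eigenfunctions with eigenvalues $O(k^2)$, elliptic regularity and Sobolev embedding yield
\begin{equation}\label{eq:reg}
\|u\|_{C^r(\overline\Omega)}\le Ck^{r+d}\|u\|_{L^2(\Omega)},\qquad r+d\le m .
\end{equation}
Rellich's identity $\int_\Gamma(x\cdot\nu)\psi_j^2\dd s=2\lambda_j$ shows that
\begin{equation}\label{eq:rellich}
\|\psi_j\|_{L^2(\Gamma)}\ge ck_j .
\end{equation}

A variation $h+tW$ has the velocity field $X=\partial_t\Phi_{h+tW}\circ\Phi_h^{-1}$. Its normal component $v_W=X\cdot\nu=(\bn\cdot\nu)W$ is $W$ times a function with positive upper and lower bounds. For real $u\in H_0^1(\Omega)\setminus\{0\}$, let $Q_W(u)$ be the derivative at $t=0$ of the logarithm of the Rayleigh quotient of $u\circ\Phi_h\circ\Phi_{h+tW}^{-1}$. It is linear in $W$ and bounded by $C\|W\|_{C^1}$. If $u\in H^2(\Omega)$, $\|u\|_{L^2}=1$ and $E=\|\nabla u\|_{L^2}^2$, a change of variables and the divergence theorem give
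\begin{equation}\label{eq:Q}
\begin{split}
E\,Q_W(u)&=\int_\Omega\Bigl(\operatorname{div}X\,(|\nabla u|^2-Eu^2)-2\nabla u\cdot DX\,\nabla u\Bigr)\dd x\\
&=-\int_\Gamma v_W(\partial_\nu u)^2\dd s+2\int_\Omega(X\cdot\nabla u)(\Delta+E)u\dd x .
\end{split}
\end{equation}

\begin{lem}\label{lem:der}
For every $M$ there is $M'$ with the following property. Let $j\ge2$ and suppose that $|\lambda_i-\lambda_j|\ge j^{-M}$ for all $i\ne j$. Then, with a consistent choice of sign, $\psi_j\in C(\Gamma_0)$ depends analytically on the boundary function in the $C^m$ ball of radius $j^{-M'}$ about $h$. Its first two derivatives are bounded there by $j^{M'}$.

Let $\dot\psi_j[W]$ denote the derivative in a smooth direction $W$. If $Z\in H^2(\Omega)$ satisfies $(\Delta+\lambda_j)Z=0$ and $\int_\Omega Z\phi_j\dd x=0$, and if $g=Z|_\Gamma$ and $W$ have disjoint supports, then
\begin{equation}\label{eq:green}
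\int_\Gamma v_W\,\psi_j\,\partial_\nu Z\dd s=-\int_\Gamma g\,\dot\psi_j[W]\dd s .
\end{equation}
\end{lem}
\begin{proof}
The pulled-back Laplacian, acting from $H^{d+2}(\Omega_0)\cap H_0^1(\Omega_0)$ to $H^d(\Omega_0)$, extends holomorphically to a fixed complex $C^m$ neighborhood of $h$. At $h$, its resolvent on the circle $|\lambda-\lambda_j|=j^{-M}/2$ is bounded between these spaces by a power of $j$, by self-adjointness and elliptic regularity. A Neumann series gives the same bound on a complex ball whose radius is a negative power of $j$. Apply the Riesz projection to $\phi_j\circ\Phi_h$ and normalize the result on a smaller ball of this kind. Cauchy's estimates then prove the first assertion.

The domain derivative $\phi_j'$ satisfies Hadamard's equations (see e.g.\ \cite{Hen})
\[
(\Delta+\lambda_j)\phi_j'=-\lambda_j'\phi_j\quad\text{in }\Omega,\qquad\phi_j'=-v_W\psi_j\quad\text{on }\Gamma .
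\]
Outside $\supp W$ the boundary does not move, so $\partial_\nu\phi_j'=\dot\psi_j[W]$ there. Green's formula for $Z$ and $\phi_j'$ gives \eqref{eq:green}.
\end{proof}

\section{Almost sure properties of the spectrum and the billiard}

\subsection{Clusters of eigenvalues}
Our beams will solve the Helmholtz equation up to an error $O(k^{5d-m})$. We need to know that a spectral window which is much wider than this error contains few eigenvalues.

\begin{proposition}\label{prop:cluster}
There are $M$ and $C$ such that, almost surely, the following holds for all large $j$.
\begin{itemize}
\item[(a)] $|\lambda_i-\lambda_j|\ge j^{-M}$ for all $i\ne j$.
\item[(b)] At most $Ck_j^{1/4}$ indices $i$ satisfy $|\lambda_i-\lambda_j|\le k_j^{10d-m}$.
\end{itemize}
\end{proposition}
\begin{proof}
In this proof $k=j^{1/d}$ and $\kappa=1/(12d)$. We use two sets of parameters:
\[
\begin{array}{lllll}
\text{(a)}&p=1,&\ell=k^{-d-2},&\Lambda=k^{d+3},&\delta=j^{-3}\Lambda^{-m-10d},\\[2pt]
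\text{(b)}&p=\lfloor k^{1/4}\rfloor,&\ell=k^{-1+2\kappa},&\Lambda=k^{1-\kappa},&\delta=k^{10d-m}.
\end{array}
\]
We claim that in both cases, for large $j$,
\begin{equation}\label{eq:prob}
\mathbb P\bigl(\log\lambda_{j+p}-\log\lambda_j\le\delta\bigr)\le Cj\Lambda^{m+10d}\delta .
\end{equation}
The right-hand side is $O(j^{-2})$; in case (b) this uses $\kappa m\ge25d$. By the Borel--Cantelli lemma, $\lambda_{j+p}-\lambda_j\ge ck^2\delta$ for all large $j$, which implies the proposition.

\emph{Step 1: some coordinate splits the cluster.} Suppose that the event in \eqref{eq:prob} occurs, and let $Y=\operatorname{span}(\phi_j,\dots,\phi_{j+p})$. Let $\sigma(W)$ be the difference between the maximum and the minimum of $Q_W$ on $Y\setminus\{0\}$. This is a seminorm, and $\sigma(W)\le C\|W\|_{C^1}$.

Take a partition of unity on $\Gamma_0$ consisting of $O(\ell^{-n})$ nonnegative functions, with supports of diameter $O(\ell)$ and $C^s$ norms $O(\ell^{-s})$. By \eqref{eq:rellich} and \eqref{eq:Q}, one of them, say $W$, satisfies $Q_W(\phi_j)\le-c\ell^n$.

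There is also a normalized $u\in Y$ with $|\partial_\nu u|\le C$ on $\supp W$. In case (a), let $\partial_\nu u$ vanish at one point of $\supp W$ and use \eqref{eq:reg}. In case (b), put $r=12d(d+1)$ and let $\partial_\nu u$ and its derivatives of order less than $r$ vanish on a $k^{-1-\kappa}$-net of $\supp W$. These are $O(k^{3\kappa n})=o(p)$ linear conditions. Taylor's formula and \eqref{eq:reg} give $|\partial_\nu u|\le Ck^{r+1+d}k^{-(1+\kappa)r}=C$ on $\supp W$.

For this $u$, formula \eqref{eq:Q} shows that $|Q_W(u)|\le Ck^{-2}\ell^n+Ck\delta=o(\ell^n)$. Hence $\sigma(W)\ge c\ell^n\ge c\Lambda^{-d}$. Now expand $W$ in the basis $(e_i)$. The coefficients are bounded, and since $\ell\Lambda\ge k^\kappa$, the terms with $\mu_i>\Lambda$ sum to $O(k^{-\infty})$ in $C^1$. There are $O(\Lambda^d)$ other terms. Therefore, for some $i$ with $\mu_i\le\Lambda$,
\begin{equation}\label{eq:split}
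\sigma(a_ie_i)\ge s_i:=c\,a_i\Lambda^{-2d}.
\end{equation}

\emph{Step 2: semiconcavity.} For a $j$-dimensional subspace $U\subset H_0^1(\Omega_0)$, let $A_U$ and $B_U$ be the matrices, in a fixed basis, of the pulled-back Dirichlet form and $L^2$ product. Put $L_U=\log\det A_U-\log\det B_U$. By the min-max principle,
\[
L:=\sum_{s\le j}\log\lambda_s=\min_UL_U .
\]
The first two derivatives of $L_U$ in $\omega_i$ are bounded by $C_1j\epsilon_i$, uniformly in $U$, where $\epsilon_i=a_i\|e_i\|_{C^1}$. Freezing the other coordinates, define for $0<t\le1$
\[
F_i(t)=2L(\omega_i)-L(\omega_i+t)-L(\omega_i-t)+C_1j\epsilon_it^2 .
\]
Using a subspace which is optimal at $\omega_i$ as a competitor at $\omega_i\pm t$, we find $F_i(t)\ge0$. When the second difference is integrated over $\omega_i\in[-1,1]$, only differences of integrals over adjacent intervals of length $t$ near $\pm1$ remain. Since $L$ is Lipschitz with constant $C_1j\epsilon_i$, this gives
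\begin{equation}\label{eq:EF}
\mathbb E\,F_i(t)\le Cj\epsilon_it^2 .
\end{equation}
On the event in \eqref{eq:prob} we can also use the pullback $U$ of $\operatorname{span}(\phi_1,\dots,\phi_{j-1},u)$, with any $u\in Y\setminus\{0\}$. These vectors are orthogonal for both forms, so
\[
L_U\le L+\delta,\qquad\partial_{\omega_i}L_U=\sum_{s<j}Q_{a_ie_i}(\phi_s)+Q_{a_ie_i}(u).
\]
Choose $u$ to minimize the last term for the competitor at $\omega_i+t$, and to maximize it for the competitor at $\omega_i-t$. We obtain $F_i(t)\ge t\sigma(a_ie_i)-2\delta$.

Let $t_i=4\delta/s_i$, which is at most $1$ for $\mu_i\le\Lambda$ and large $j$. Then \eqref{eq:split} implies $F_i(t_i)\ge2\delta$. By \eqref{eq:EF}, \eqref{eq:amp} and $\epsilon_i\le Ca_i\Lambda^{2d}$, the latter event has probability at most $Cj\epsilon_i\delta/s_i^2\le Cj\Lambda^{m+9d}\delta$. Summing over $i$ proves \eqref{eq:prob}.
\end{proof}

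\subsection{The domain derivative where the normal derivative is small}

\begin{proposition}\label{prop:small}
Almost surely, for every $q$ there is $Q$ such that, for all large $j$ and all $W\in C^\infty(\Gamma_0)$,
\begin{equation}\label{eq:small}
\int_{\{|\psi_j|\le k_j^{-Q}\}}|\dot\psi_j[W]|\dd s\le k_j^{-q}\,\|W\|_{H^{m+6d}(\Gamma_0)} .
\end{equation}
\end{proposition}
\begin{proof}
Let $G_j$ be the event in Proposition~\ref{prop:cluster}(a), let $M'$ be as in Lemma~\ref{lem:der}, and let $\tau=j^{-s}$ with a positive integer $s$. Fix $y\in\Gamma_0$ and all coordinates except $\omega_i$. Consider the set of $\omega_i$ for which
\begin{equation}\label{eq:bad}
G_j\text{ holds},\qquad|\psi_j(y)|\le\tau^3,\qquad|\partial_{\omega_i}\psi_j(y)|\ge i^2\tau .
\end{equation}
If two of its points $t,t'$ satisfy $|t-t'|<\tau j^{-M'}$, Taylor's formula gives $\frac12i^2\tau|t-t'|\le2\tau^3$. The set therefore has measure at most $Cj^{M'}\tau i^{-2}$.

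Let $S_j$ be the set of $y$ for which \eqref{eq:bad} holds for some $i$. By Fubini's theorem its expected measure is at most $Cj^{M'}\tau$. Markov's inequality and the Borel--Cantelli lemma show that, almost surely, for every $s$ and all large $j$, the event $G_j$ holds and $|S_j|\le j^{M'+2}\tau$.

Write $W=\sum_iw_ia_ie_i$. By \eqref{eq:amp} and the Cauchy--Schwarz inequality, $\sum_ii^2|w_i|\le C\|W\|_{H^{m+6d}}$. Thus $|\dot\psi_j[W]|\le C\tau\|W\|_{H^{m+6d}}$ on $\{|\psi_j|\le\tau^3\}\setminus S_j$. On $S_j$ we use the bound $j^{M'}\|W\|_{C^m}$. Altogether, the integral over $\{|\psi_j|\le\tau^3\}$ is at most $Cj^{2M'+2-s}\|W\|_{H^{m+6d}}$. It remains to choose $s$, and then $Q$, sufficiently large.
\end{proof}

\subsection{Trajectories with distinct vertices}
A \emph{chord} is a segment whose interior lies in $\Omega$ and which meets $\Gamma$ transversally at both ends. A \emph{trajectory} is a finite sequence of vertices on $\Gamma$ such that consecutive vertices are joined by chords and the law of reflection holds at each intermediate vertex.

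\begin{proposition}\label{prop:distinct}
Almost surely, every trajectory is a limit of trajectories with the same number of vertices, whose vertices are pairwise distinct.
\end{proposition}
\begin{proof}
Fix a starting point and a direction from a countable dense subset of $\R^d\times S^n$, and integers $a\ge1$ and $b\ge a+2$. Consider the open set of $h$ for which the starting point lies in $\Omega$ and the first $b$ contacts $\Phi_h(y_1),\dots,\Phi_h(y_b)$ of the reflected ray with $\Gamma$ are transversal. With $y_a$ and $y_b$ held fixed, $(y_{a+1},\dots,y_{b-1})$ is a critical point of the length $\sum_{s=a}^{b-1}|\Phi_h(y_{s+1})-\Phi_h(y_s)|$. Let $\mathsf H$ be its Hessian and $J=\det\mathsf H$. The function $J$ is of class $C^{m-2}$ in any finite set of the coordinates $\omega_i$.

We claim that $J=0$ has probability zero. The matrix $\mathsf H$ is block tridiagonal, and its off-diagonal $n\times n$ blocks are invertible by transversality. Its kernel thus has dimension at most $n$. Since the span of the $e_i$ is dense in $C^2(\Gamma_0)$, it contains a function $W$ which, at all points $y_s$, vanishes together with its gradient and has positive definite Hessian. For small $t$, replacing $h$ by $h+tW$ leaves the ray unchanged. It replaces $\mathsf H$ by $\mathsf H+t\mathsf P$, where $\mathsf P$ is block diagonal and positive definite, because the gradient of the length with respect to a vertex is a positive multiple of $\nu$. The polynomial $\det(\mathsf H+t\mathsf P)$ vanishes at $t=0$ to order at most $n$. Hence each zero of $J$ belongs to one of the countably many sets
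\[
\{\partial_\omega^\alpha J=0,\ \partial_{\omega_i}\partial_\omega^\alpha J\ne0\},\qquad|\alpha|<n .
\]
Such a set meets each line in the $i$-th coordinate direction in a countable set, so it is null. Almost surely, then, $J\ne0$ for all the countably many choices made above.

Now suppose that the $a$-th and $b$-th vertices coincide on an open set of initial conditions with transversal contacts. Necessarily $b\ge a+2$. Choose an initial condition in this open set from our countable family. Varying the direction at the $a$-th vertex, with this vertex fixed, gives a family of critical points of the length with fixed ends. Then $J=0$, a contradiction. So each coincidence of vertices occurs only on a relatively closed, nowhere dense set of initial conditions. Starting a given trajectory shortly before its first vertex, we obtain the assertion.
\end{proof}

\section{Beams along billiard trajectories}
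This section is deterministic. Its purpose is to reflect beams at a $C^m$ boundary with an error of order nearly $k^{-m}$, whose exponent does not deteriorate with the number of reflections. Families indexed by $k$ may depend on further parameters, and all bounds are uniform in them.

\subsection{Recap: Herglotz waves and their wavefront sets}
A \emph{beam} is a family of entire solutions of the Helmholtz equation
\[
H(x)=k^{n/2}\int_{S^n}\rme^{\rmi kx\cdot\xi}a(\xi)\dd\xi,\qquad\|a\|_{L^2}\le C,
\]
where $a$ is compactly microlocalized with semiclassical parameter $1/k$. For each unit vector $e$,
\begin{equation}\label{eq:bern}
|(e\cdot\nabla)^sH|\le Ck^{n/2+s},\qquad\text{with }C\text{ independent of }s .
\end{equation}
We identify $(\xi,-x)\in T^*S^n$, where $x\perp\xi$, with the oriented line $x+\R\xi$. Then the semiclassical wavefront set of $a$ is a compact set $\WF(H)$ of oriented lines. We use two standard facts, which follow from nonstationary phase and the transformation rules for wavefront sets (see \cite[Ch.~8]{Zw}).

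First, $H$ and all its derivatives are $O(k^{-\infty})$ on compact sets that meet no line of $\WF(H)$. Second, let $(x',x_d)$ be any Cartesian coordinates, $\gamma(\eta)=(1-|\eta|^2)^{1/2}$ and $D'=-\rmi\nabla_{x'}$. Up to $O(k^{-\infty})$, the beams with directions in $\{\pm\xi_d>0\}$ are the functions
\[
\Hc_\pm b=\rme^{\pm\rmi kx_d\gamma(D'/k)}\,\theta(D'/k)\,b ,
\]
where $b$ is bounded in $L^2(\R^n)$ and compactly microlocalized, and $\theta\in C_c^\infty(\{|\eta|<1\})$ equals $1$ near the frequencies in $\WF(b)$. Indeed, $a$ is the semiclassical Fourier transform of $b$, up to a smooth factor. A point $(x',\eta)\in\WF(b)$ corresponds to the line through $(x',0)$ with direction $(\eta,\pm\gamma(\eta))$.

\subsection{A single reflection}
Choose coordinates centered at a boundary point in which $\Omega$ is locally $\{x_d>f(x')\}$, with $f(0)=0$ and $\nabla f(0)=0$. Fix $|\eta_0|<1$. Let $\epsilon>0$ be small, and let $\rho>0$ be small depending on $\epsilon$. Let $0\le\theta\le1$ equal $1$ for $|\eta-\eta_0|\le10\epsilon$ and vanish for $|\eta-\eta_0|\ge20\epsilon$. Cutting off $f$ outside $\{|x'|\le10\rho\}$, we may assume that
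\[
f\in C_c^m(\R^n),\qquad\|f\|_\infty\le C\rho^2,\qquad\|\nabla f\|_\infty\le C\rho .
\]
Define the traces $T_\pm b(x')=(\Hc_\pm b)(x',f(x'))$ and the boxes $\Bc_s=\{|x'|\le s\rho,\ |\eta-\eta_0|\le s\epsilon\}$. A bounded family $u$ in $L^2(\R^n)$ is \emph{concentrated in} $\Bc_s$ if
\[
\|u\|_{L^2(|x'|>s\rho)}+\|\mathbf 1_{\{|\eta-\eta_0|>s\epsilon\}}(D'/k)u\|_{L^2}=O(k^{d-m}).
\]

\begin{lem}\label{lem:reflect}
If $b$ is concentrated in $\Bc_1$, then $T_\pm b$ is concentrated in $\Bc_2$. Moreover, there are linear operators $S_\pm$ on $L^2(\R^n)$, of norm at most $3$, such that for $u$ concentrated in $\Bc_2$,
\[
\|T_\pm S_\pm u-u\|_{L^2}=O(k^{d-m}),\qquad\WF(S_\pm u)\subset\Bc_5 ,
\]
and the semiclassical Fourier transform of $S_\pm u$ is supported in $\{|\eta-\eta_0|\le5\epsilon\}$.
\end{lem}
\begin{proof}
We treat $T=T_+$; the other sign is identical. For $s=1,2$ put
\[
K_s(z,t)=(2\pi)^{-n}\int\rme^{\rmi(z\cdot\eta+t\gamma(\eta))}\theta(\eta)^s\dd\eta .
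\]
These functions and all their derivatives decrease rapidly in a cone $|t|\le c|z|$. The operator $\Ec=\theta^2(D'/k)-TT^*$ has the kernel
\[
k^n\Bigl[K_2\bigl(k(x-y),0\bigr)-K_2\bigl(k(x-y),k(f(x)-f(y))\bigr)\Bigr],\qquad x,y\in\R^n .
\]
Schur's test gives $\|\Ec\|\le C_\epsilon\rho\le1/2$. Hence $\|T\|^2\le3/2$, and $P=(1-\Ec)^{-1}$ has norm at most $2$.

We claim that $T$, $T^*$ and $P$ map families concentrated in $\Bc_s$ to families concentrated in $\Bc_{s+1}$. The kernel of $T$ is $k^nK_1(k(x-y),kf(x))$, which is $O((k|x-y|)^{-\infty})$ for $|x-y|\ge\rho$. After conjugation with the unitary semiclassical Fourier transform, $T-\theta(D'/k)$ has the kernel
\[
\Bigl(\frac k{2\pi}\Bigr)^n\theta(\eta)\int\rme^{\rmi kx\cdot(\eta-\zeta)}\bigl(\rme^{\rmi kf(x)\gamma(\eta)}-1\bigr)\dd x .
\]
Insert a cutoff equal to $1$ on $\supp f$ and treat the two terms separately. For $|\eta-\zeta|\ge\epsilon$, both phases are $C^m$ and have gradients of size at least $|\eta-\zeta|/2$. Integrating by parts $m-1$ times bounds the kernel by $Ck^{d-m}|\eta-\zeta|^{1-m}$. Schur's test proves the claim for $T$ and $T^*$.

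For $P$ we use commutators, as in \cite{Bea}. Commuting $\Ec$ with a component of $D'$ amounts to applying $\partial_x+\partial_y$ to its kernel. Up to $m-1$ such operations produce only factors $k(\partial^\alpha f(x)-\partial^\alpha f(y))=O(k|x-y|)$. These iterated commutators are therefore bounded uniformly in $k$, and so are those with the components of $kx$. By the Leibniz rule, the same holds for $P$. For $A=D'$ or $A=kx$, and sets $F,F'\subset\R^n$, it follows that
\[
\|\mathbf 1_F(A)\,P\,\mathbf 1_{F'}(A)\|\le C\dist(F,F')^{1-m}.
\]
To see this, average $\rme^{\rmi t\cdot A}P\rme^{-\rmi t\cdot A}$ against a rescaled mollifier whose Fourier transform equals $1$ near $0$ and is supported in the open ball of radius $\dist(F,F')$. The average vanishes between the two projections, and Taylor's formula bounds its distance to $P$. This proves the claim for $P$.

Let $\alpha_1(\eta)$ and $\alpha_2(x')$ be smooth cutoffs with values in $[0,1]$, whose product is $1$ on $\Bc_4$ and is supported in $\Bc_5$. Set $S_+=\alpha_1(D'/k)\alpha_2T^*P$. As $Pu$ is concentrated in $\Bc_3$ and $T^*Pu$ in $\Bc_4$, we have, modulo $O(k^{d-m})$,
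\[
TS_+u=TT^*Pu=u-\bigl(1-\theta^2(D'/k)\bigr)Pu=u .
\]
The other properties follow from the definition.
\end{proof}

\subsection{Approximate solutions along a trajectory}

\begin{proposition}\label{prop:beam}
Let $x_0,\dots,x_{I+1}$ be a trajectory with pairwise distinct vertices, let $1\le l\le I$, and let $V_0,V_{I+1}\subset\Gamma$ be neighborhoods of its ends. There are a neighborhood $V\subset\Gamma$ of $x_l$, a compact set $K\subset(V_0\cup V_{I+1})\setminus\overline V$ and constants $L,c,C>0$ with the following property.

Let $k$ be large, and let $y_1,\dots,y_p\in V$ have mutual distances at least $L/k$. Then there are $z\in H^{d+2}(\Omega)$ and beams $H_0,H_I$, all depending linearly on $\alpha\in\C^p$, such that for $|\alpha|=1$
\begin{itemize}
\item[(i)] $\|(\Delta+k^2)z\|_{H^d(\Omega)}\le Ck^{5d-m}$ and $\|z\|_{C^2(\overline\Omega)}\le Ck^{d+2}$;
\item[(ii)] $g=z|_\Gamma$ is supported in $K$ and $|g|\le|H_0|+|H_I|$;
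\item[(iii)] $\max_s|\nabla z(y_s)|\ge ck$.
\end{itemize}
\end{proposition}
\begin{proof}
Shrinking $V_0$ and $V_{I+1}$, choose small neighborhoods $V_i\subset\Gamma$ of all vertices, with disjoint closures. Let $0\le\chi_i\le1$ be a smooth cutoff equal to $1$ near the chord $[x_i,x_{i+1}]$. By transversality, its support can be chosen so that it meets $\Gamma$ only in $V_i\cup V_{i+1}$, and so that the line through the chord meets $\supp\chi_i\cap\overline\Omega$ only in the chord. If $\WF(H_i)$ lies in a sufficiently small neighborhood $\mathcal L_i$ of this oriented line, then $(\Delta+k^2)(\chi_iH_i)$ is $O(k^{-\infty})$ in $C^\infty(\overline\Omega)$. Moreover, on $\Gamma$ the function $\chi_iH_i$ is negligible outside small neighborhoods of $x_i$ and $x_{i+1}$, on which the cutoffs of the adjacent chords equal $1$.

At each intermediate vertex we use Lemma~\ref{lem:reflect}, with $\eta_0$ the tangential component of the direction of the trajectory. We choose $(\epsilon,\rho)$ successively, going from the two ends towards $x_l$. At each vertex we require that the lines given by $\Bc_5$ belong to the sets $\mathcal L_i$, and that they correspond to interior points of $\Bc_1$ at the neighboring vertices already treated.

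Work in the coordinates at $x_l$ and let $V$ be the part of the graph over $\{|x'|<\rho\}$. Fix a Schwartz function $\Theta$ with $\Theta(0)=1$ whose Fourier transform is supported in the unit ball, and put
\[
u(x')=(\epsilon k)^{n/2}\,\rme^{\rmi k\eta_0\cdot x'}\sum_{s=1}^p\alpha_s\,\Theta\bigl(\epsilon k(x'-y_s')\bigr).
\]
Below, $C_0$ denotes constants that are independent of the value of $\epsilon$ at $x_l$. If $L$ is large, depending on $\epsilon$, then diagonal dominance gives, for $|\alpha|=1$,
\begin{equation}\label{eq:sample}
\|u\|_{L^2}\le C_0,\qquad\Bigl(\sum_s|u(y_s')|^2\Bigr)^{1/2}\ge\tfrac12(\epsilon k)^{n/2}.
\end{equation}
The family $u$ is concentrated in $\Bc_2$. Define $H_l=\Hc_+S_+u$ and $H_{l-1}=-\Hc_-S_-u$. At a later vertex $x_i$, $l<i\le I$, write $H_{i-1}=\Hc_-b+O(k^{-\infty})$ and put $H_i=-\Hc_+S_+T_-b$. At the earlier vertices proceed backwards, with the signs $\pm$ exchanged. Each step is linear and bounded in $L^2$ uniformly in $k$.

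By Lemma~\ref{lem:reflect}, the trace of $\sum_i\chi_iH_i$ on $V_1\cup\dots\cup V_I$ is $O(k^{d-m})$ in $L^2$. By \eqref{eq:bern} it is $O(k^{d+m})$ in $H^m$. Interpolation bounds its $H^{d+2}$ norm by $Ck^{3d+4-m}\le Ck^{5d-m}$. Subtract from $\sum_i\chi_iH_i$ a bounded linear extension of this part of the trace to $H^{d+2}(\Omega)$. The result $z$ satisfies (i) and (ii).

It remains to prove (iii). The same interpolation shows that $H_l(y_s)$ and $-H_{l-1}(y_s)$ equal $u(y_s')+O(k^{5d-m})$. Hence
\[
\frac1{\rmi k}\,\partial_dz(y_s)=2\gamma(\eta_0)u(y_s')+\sum_\pm(\Hc_\pm r_\pm)(y_s)+O(k^{5d-m}),\qquad r_\pm=\bigl(\gamma(D'/k)-\gamma(\eta_0)\bigr)S_\pm u ,
\]
and $\|r_\pm\|_{L^2}\le C_0\epsilon$. Let $\tilde\theta$ be a cutoff equal to $1$ for $|\eta-\eta_0|\le5\epsilon$ and supported in $\{|\eta-\eta_0|\le6\epsilon\}$. The functionals $r\mapsto(\Hc_\pm\tilde\theta(D'/k)r)(y_s)$ have the Gram matrix
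\[
\Bigl(\frac k{2\pi}\Bigr)^n\int\tilde\theta(\eta)^2\,\rme^{\rmi k(y_s-y_t)\cdot(\eta,\pm\gamma(\eta))}\dd\eta .
\]
Its diagonal entries are at most $C_0(\epsilon k)^n$. By nonstationary phase, the others are bounded by $C_\epsilon k^n(k|y_s-y_t|)^{-n-1}$. For large $L$ its norm is therefore at most $C_0(\epsilon k)^n$. Together with \eqref{eq:sample} and $p\le Ck^n$, this gives
\[
\Bigl(\sum_s|\partial_dz(y_s)|^2\Bigr)^{1/2}\ge k(\epsilon k)^{n/2}\bigl(\gamma(\eta_0)-C_0\epsilon\bigr)-o(1).
\]
The parameter $\epsilon$ at $x_l$ is chosen last, so we may assume that $C_0\epsilon\le\gamma(\eta_0)/2$. Using $p\le Ck^n$ once more yields (iii).
\end{proof}

\section{Polynomial lower bounds for eigenfunctions}
Fix a realization $\Omega$ for which Propositions~\ref{prop:cluster}, \ref{prop:small} and~\ref{prop:distinct} hold, and a nonempty open set $\Sigma\subset\Gamma$. We abbreviate $k=k_j$. A \emph{cell} is a ball of radius $1/k$.

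We call $x\in\Gamma$ \emph{controlled} if it has a neighborhood $V\subset\Gamma$, and there is $\beta<1/2$, with the following property. For every $q$ there is $Q$ such that, for all large $j$,
\begin{equation}\label{eq:ctrl}
\sup_\Sigma|\psi_j|\le k^{-Q}\quad\Longrightarrow\quad V\cap\{|\psi_j|>k^{-q}\}\ \text{is covered by at most }k^\beta\text{ cells}.
\end{equation}
The set $\Gc$ of controlled points is open and contains $\Sigma$.

\subsection{Propagation along a trajectory}

\begin{proposition}\label{prop:step}
If the two ends of a trajectory with pairwise distinct vertices are controlled, then all its vertices are controlled.
\end{proposition}
\begin{proof}
Let $V_0$ and $V_{I+1}$ be neighborhoods of the ends as in \eqref{eq:ctrl}, with a common exponent $\beta\in[1/4,1/2)$. For an intermediate vertex $x_l$, take $V$ and $L$ from Proposition~\ref{prop:beam}. We verify \eqref{eq:ctrl} for $V$ with any exponent $\beta'\in(\beta,1/2)$.

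Let $q>0$ be given. A number $q_1$, depending only on $q$, $d$ and $m$, will be fixed below. Let $Q_1$ be the exponent that Proposition~\ref{prop:small} assigns to $2q_1+d$. Let $Q$ be an exponent that \eqref{eq:ctrl} assigns to $Q_1$ for both $V_0$ and $V_{I+1}$. Assume that $j$ is large and $\sup_\Sigma|\psi_j|\le k^{-Q}$. Then
\begin{equation}\label{eq:cells}
(V_0\cup V_{I+1})\cap\{|\psi_j|>k^{-Q_1}\}\ \text{is covered by at most }2k^\beta\text{ cells}.
\end{equation}
Suppose that $V\cap\{|\psi_j|>k^{-q}\}$ cannot be covered by $k^{\beta'}$ cells. Then it contains points $y_1,\dots,y_p$ with mutual distances at least $L/k$, where $p\ge ck^{\beta'}$. Take $z$, $g$, $H_0$ and $H_I$ from Proposition~\ref{prop:beam}, and put $F=(\Delta+k^2)z$.

\emph{Step 1: choice of the coefficients.} We impose the following linear conditions on $\alpha\in\C^p$:
\begin{itemize}
\item $\int_\Omega z\phi_j\dd x=0$;
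\item $\int_\Omega F\phi_i\dd x=0$ whenever $|\lambda_i-\lambda_j|\le k^{10d-m}$;
\item all derivatives of $H_0$ and $H_I$ of order less than $\lceil\log k\rceil$ vanish at the centers of the cells in \eqref{eq:cells}.
\end{itemize}
By Proposition~\ref{prop:cluster}(b), there are $O(k^\beta(\log k)^d)=o(p)$ conditions, so they have a solution with $|\alpha|=1$. By \eqref{eq:bern} we have $|g|\le Ck^{n/2}$ everywhere. On the cells in \eqref{eq:cells}, Taylor's formula gives
\begin{equation}\label{eq:gsmall}
|g|\le Ck^{n/2}/\lceil\log k\rceil!=O(k^{-\infty}).
\end{equation}

\emph{Step 2: an exact solution.} Define
\[
\zeta=\sum_{|\lambda_i-\lambda_j|>k^{10d-m}}\frac{\int_\Omega F\phi_i\dd x}{\lambda_i-\lambda_j}\,\phi_i .
\]
Then $(\Delta+k^2)\zeta=-F$, $\zeta|_\Gamma=0$ and $\|\zeta\|_{L^2}\le Ck^{-5d}$. By elliptic regularity,
\[
\|\zeta\|_{C^2}\le C\|\zeta\|_{H^{d+2}}\le Ck^{d+3}\bigl(\|\zeta\|_{L^2}+\|F\|_{H^d}\bigr)=o(1).
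\]
The function $Z=z+\zeta$ solves $(\Delta+\lambda_j)Z=0$, has trace $g$ and is orthogonal to $\phi_j$. As it vanishes on $V$, property (iii) gives a point $y_s$ with $|\partial_\nu Z(y_s)|\ge1$.

\emph{Step 3: testing the domain derivative.} The product $\psi_j\partial_\nu Z$ has modulus at least $k^{-q}$ at $y_s$. By \eqref{eq:reg} and property (i), its Lipschitz constant is $O(k^{2d+4})$. Let $W\ge0$ be a standard smooth bump of height one and radius $k^{-q-2d-5}$, centered at $y_s$. For a suitable $q_1=q_1(q,d,m)$ and large $k$,
\begin{equation}\label{eq:lower}
\Bigl|\int_\Gamma v_W\psi_j\,\partial_\nu Z\dd s\Bigr|\ge k^{-q_1},\qquad\|W\|_{H^{m+6d}}\le k^{q_1}.
\end{equation}
The supports of $W$ and $g$ are disjoint, so \eqref{eq:green} applies. We split its right-hand side into two parts. By \eqref{eq:small}, the set $\{|\psi_j|\le k^{-Q_1}\}$ contributes at most $Ck^{n/2}k^{-2q_1-d}k^{q_1}=o(k^{-q_1})$. On the rest of $\supp g$ we have \eqref{eq:gsmall}, while $\dot\psi_j[W]$ is polynomially bounded by Lemma~\ref{lem:der}. This part is $O(k^{-\infty})$. We have reached a contradiction with \eqref{eq:lower}.
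\end{proof}

\subsection{Propagation to the whole boundary}

\begin{proposition}\label{prop:all}
Every point of $\Gamma$ is controlled.
\end{proposition}
\begin{proof}
For $x\in\Gamma$, apply Sard's theorem to the radial projection of $\Gamma\setminus\{x\}$ from $x$. It shows that the inward directions at $x$ which define a chord form an open set of full measure. On this set, the other end of the chord depends on the direction through a local diffeomorphism.

We first show that $\Gc$ is dense. Suppose that $B=\Gamma\setminus\overline\Gc$ is not empty. We claim that some chord joins $\Gc$ to $B$, and assume the contrary. Any $x\in\Gamma$ is an end of a chord $[x,y]$, and all pairs of points in small neighborhoods $U_x$ and $U_y$ are joined by chords as well. Since $U_y$ meets the dense set $\Gc\cup B$, the set $U_x$ misses $B$ or misses $\Gc$. Hence $\overline\Gc$ and $B$ are unions of components of $\Gamma$. A shortest segment between them is normal to $\Gamma$ at both ends, and its interior does not meet $\Gamma$. As $\Omega$ is connected, each component of $\R^d\setminus\overline\Omega$ has connected boundary, by the Jordan--Brouwer theorem. The segment therefore runs in $\Omega$ and is a chord. This proves the claim.

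The chords from $\Gc$ to $B$ thus form a nonempty open subset of the phase space of the billiard map. This map is defined almost everywhere and preserves a finite smooth measure. By Poincar\'e recurrence, there is a trajectory which starts in $\Gc$, has its second vertex in $B$ and ends in $\Gc$. By Proposition~\ref{prop:distinct}, we may assume that its vertices are distinct. This contradicts Proposition~\ref{prop:step}, so $\Gc$ is dense.

Now let $x\in\Gamma$ be arbitrary. The inward directions at $x$ which define a chord ending in $\Gc$ form an open dense set. This set contains two distinct directions that are mirror images with respect to the normal line. They give a trajectory $x_0,x,x_2$ with distinct vertices and controlled ends. By Proposition~\ref{prop:step}, $x$ is controlled.
\end{proof}

\begin{thm}\label{th:eig}
Let $d\ge2$ and $m\ge300d^2$. Almost every bounded connected $C^m$ domain $\Omega\subset\R^d$ has the following property. For each nonempty open set $\Sigma\subset\partial\Omega$ there are $c,C,N>0$ such that
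\begin{equation}\label{eq:eig}
\|\partial_\nu\phi_j\|_{L^2(\Sigma)}\ge c\,k_j^{-N}\qquad\text{for all }j,
\end{equation}
and, for all $k\ge1$ and $w\in H^2(\Omega)\cap H_0^1(\Omega)$,
\begin{equation}\label{eq:obs}
\|w\|_{L^2(\Omega)}\le Ck^N\Bigl(\|(\Delta+k^2)w\|_{L^2(\Omega)}+\|\partial_\nu w\|_{L^2(\Sigma)}\Bigr).
\end{equation}
\end{thm}
\begin{proof}
Apply Proposition~\ref{prop:all} with a nonempty open set $\Sigma'\Subset\Sigma$ in place of $\Sigma$. By compactness of $\Gamma$, there are $\beta<1/2$ and $Q$ such that, for large $j$, the inequality $\sup_{\Sigma'}|\psi_j|\le k^{-Q}$ implies that $\{|\psi_j|>k^{-d}\}$ is covered by $Ck^\beta$ cells. We show that no such covering exists.

Let $G_k$ be the outgoing fundamental solution of $-\Delta-k^2$. Green's representation of $\phi_j$ and the jump relation give
\[
\psi_j(x)=2\int_\Gamma\partial_{\nu_x}G_k(x-y)\,\psi_j(y)\dd s(y),\qquad x\in\Gamma .
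\]
With $r=|x-y|$ we have $|\nu_x\cdot(x-y)|\le Cr^2$, so the kernel is bounded by $C(r^{1-n}+k^{n/2}r^{1-n/2})$. The integral of this bound over the part of $\Gamma$ in any cell is $O(k^{-1/2})$, and its integral over $\Gamma$ is $O(k^{n/2})$. A covering as above would therefore imply
\[
\|\psi_j\|_\infty\le Ck^{\beta-1/2}\|\psi_j\|_\infty+Ck^{n/2-d},
\]
which contradicts \eqref{eq:rellich} for large $j$. Thus $\sup_{\Sigma'}|\psi_j|>k^{-Q}$, and the Lipschitz bound from \eqref{eq:reg} gives \eqref{eq:eig} for large $j$. For the finitely many other indices, the left-hand side of \eqref{eq:eig} is positive by unique continuation.

To prove \eqref{eq:obs}, let $k\ge1$ be arbitrary. Write $w=w_0+w_1$, where $w_0$ is the projection onto the eigenspace of an eigenvalue closest to $k^2$. Proposition~\ref{prop:cluster}(a) and elliptic regularity bound $\|w_1\|_{H^2}$, and hence $\|\partial_\nu w_1\|_{L^2(\Gamma)}$, by $Ck^{C}\|(\Delta+k^2)w\|_{L^2}$. Moreover, $\|w_0\|_{L^2}\le Ck^C\|\partial_\nu w_0\|_{L^2(\Sigma)}$. For simple eigenvalues this is \eqref{eq:eig}, and on the finitely many multiple eigenspaces it follows from unique continuation. Combining these bounds and increasing $N$ gives \eqref{eq:obs}.
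\end{proof}

\section{From bounded domains to scattering}

\subsection{The resolvent at real frequencies}
We now apply the model of Section~\ref{sec:model} to the obstacle, which need not be connected. We write $B_R$ for the ball of radius $R$ about the origin.

\begin{thm}\label{th:main}
Let $d\ge2$ and $m\ge300d^2$. For almost every bounded $C^m$ obstacle $D\subset\R^d$ with connected exterior, and every $\chi\in C_c^\infty(\R^d)$, there are $C$ and $N$ such that
\[
\|\chi\mathcal R(k)\chi\|_{L^2(D^+)\leftarrow L^2(D^+)}\le Ck^N\qquad\text{for all }k\ge1 .
\]
\end{thm}
\begin{proof}
Let $D_0$ be the smooth reference obstacle. It suffices to treat cutoffs supported in $B_R$, for each large integer $R$. We may assume that $R>4r_0$ and that $B_{R/2}$ contains $D_0$ and its collar. The connected set $\Omega_0=B_{9R}\setminus\overline{D_0}$ fits into Section~\ref{sec:model} if we keep the given random perturbation of $\partial D_0$ and add an independent small one on $\partial B_{9R}$. By Theorem~\ref{th:eig} and Fubini's theorem, for almost every $D$ there is an outer boundary $\Sigma\subset\{|x|>8R\}$ such that \eqref{eq:obs} holds in the domain between $\partial D$ and $\Sigma$.

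Let $u$ solve \eqref{eq:helm} with $\supp f\subset B_R$. Put $U=\|u\|_{L^2(D^+\cap B_{6R})}$ and $A=\{5R<|x|<8R\}$. Apply \eqref{eq:obs} to $u$ times a cutoff which equals $1$ on $B_{6R}$ and is supported in $B_{7R}$. With interior elliptic estimates, this gives
\begin{equation}\label{eq:U}
U\le Ck^{N+1}\bigl(\|f\|_{L^2}+\|u\|_{L^2(A)}\bigr).
\end{equation}

We estimate the last term by separation of variables, as in \cite{Burq}. For $|x|=r\ge R$, each spherical harmonic coefficient of $u$ is a multiple of $r^{-n/2}Y_\mu(kr)$. Here $Y_\mu(t)=(\pi t/2)^{1/2}H^{(1)}_\mu(t)$ with $\mu\ge0$, and $|Y_\mu(t)|\to1$ as $t\to\infty$. By \cite[\S13.74]{Wat}, we have $|Y_\mu(t)|^2\le t(t^2-\mu^2)^{-1/2}$ for $t>\mu$, and $|Y_\mu|$ is decreasing if $\mu>1/2$.

For $\mu\le4kR$, the first fact bounds the coefficient on $A$ by the corresponding coefficient of the far field $u_\infty$. For $\mu>4kR$, Bessel's equation gives $|Y_\mu|''\ge|Y_\mu|$ on $[kR,2kR]$. Monotonicity then yields $|Y_\mu(kr)|\le|Y_\mu(kR)|/\cosh(kR)$ for $r\ge2R$. Hence
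\[
\|u\|_{L^2(A)}\le C\|u_\infty\|_{L^2(S^n)}+C\rme^{-kR}\|u\|_{L^2(\partial B_R)} .
\]
Green's formula gives $k\|u_\infty\|^2_{L^2}=|\operatorname{Im}\int f\overline u\dd x|\le\|f\|_{L^2}U$, and the trace on $\partial B_R$ is bounded by $C(kU+\|f\|_{L^2})$. Inserting these bounds into \eqref{eq:U}, we find
\[
U\le Ck^{N+1}\Bigl(\|f\|_{L^2}+\|f\|_{L^2}^{1/2}U^{1/2}+k\rme^{-kR}U\Bigr).
\]
For large $k$ it follows that $U\le Ck^{2N+2}\|f\|_{L^2}$. On compact intervals of positive wave numbers, the cut-off resolvent is bounded by continuity.
\end{proof}

\subsection{Resonances and decay in the time domain}
The cut-off resolvent continues meromorphically across the positive real axis, and its poles are the resonances. For odd $d$ it is meromorphic in $\C$ and has no real poles \cite{DZ}. The passage from real frequencies to the following statements is standard (see \cite{PV,Vod}), and we include the short argument.

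\begin{cor}\label{cor:decay}
Let $D$ be an obstacle for which the conclusion of Theorem~\ref{th:main} holds.
\begin{itemize}
\item[(a)] There are $c,N_1>0$ such that $\{\operatorname{Re}k\ge1,\ |\operatorname{Im}k|\le c(\operatorname{Re}k)^{-N_1}\}$ contains no resonance.
\item[(b)] Let $d$ be odd and $R>0$. There is an integer $N_2$ such that, for every integer $p\ge1$, the solution of the Dirichlet wave equation in $D^+$ with Cauchy data $u_0,u_1\in C_c^\infty(D^+\cap B_R)$ satisfies
\[
\|u(t)\|_{H^1(D^+\cap B_R)}+\|\partial_tu(t)\|_{L^2(D^+\cap B_R)}\le C_p\,t^{-p}\bigl(\|u_0\|_{H^{pN_2}}+\|u_1\|_{H^{pN_2}}\bigr),\qquad t\ge1 .
\]
\end{itemize}
\end{cor}
\begin{proof}
Let $\chi_1,\chi\in C_c^\infty(\R^d)$, with $\chi_1=1$ near $\overline D$ and $\chi=1$ near $\supp\chi_1\cup\overline{B_R}$. Put $\mathcal X(k)=\chi\mathcal R(k)\chi$, and let $\mathcal X_0(k)$ be the cut-off free resolvent. Vodev's identity \cite{Vod} reads
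\begin{multline*}
\mathcal X(k)-\mathcal X(k_0)=(k^2-k_0^2)\,\mathcal X(k)\chi_1(2-\chi_1)\mathcal X(k_0)\\
+\bigl(1-\chi_1-\mathcal X(k)[\Delta,\chi_1]\bigr)\bigl(\mathcal X_0(k)-\mathcal X_0(k_0)\bigr)\bigl(1-\chi_1+[\Delta,\chi_1]\mathcal X(k_0)\bigr).
\end{multline*}
For real $k_0\ge1$ and $|k-k_0|\le1/2$, the difference $\mathcal X_0(k)-\mathcal X_0(k_0)$ is $O(|k-k_0|)$ from $L^2$ to $H^1$. By Theorem~\ref{th:main} and elliptic estimates, $\mathcal X(k_0)$ is polynomially bounded from $L^2$ to $H^1$. For $|k-k_0|\le2ck_0^{-N_1}$, with suitable $c$ and $N_1$, we can therefore solve for $\mathcal X(k)$ by a Neumann series. The solution is holomorphic and polynomially bounded. This proves (a). Cauchy's estimates also give $\|\partial_k^p\mathcal X(k)\|_{H^1\leftarrow L^2}\le C_pk^{C(p+1)}$ for real $k\ge1$.

For odd $d$, these bounds extend to all real $k$, with $1+|k|$ in place of $k$, because $\mathcal X$ has no real poles and is symmetric under complex conjugation. By Stone's formula, for every integer $s\ge0$,
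\[
\chi u(t)=\frac1{2\pi\rmi}\int_\R\rme^{-\rmi tk}\,\frac{\mathcal X(k)-\mathcal X(-k)}{(1+k^2)^s}\,(1-\Delta)^s(ku_0+\rmi u_1)\dd k .
\]
Take $s$ to be a sufficiently large multiple of $p$, and integrate by parts $p$ times in this formula and in its time derivative. This proves (b).
\end{proof}

\begin{rem}[Scope of the result]
The exponent in Theorem~\ref{th:main} depends on $m$ and on the obstacle, through the number of trajectories needed in Proposition~\ref{prop:all}, and the proof gives no useful numerical value for it. The threshold $300d^2$ has not been optimized. Finite smoothness is essential: by the quasimode constructions in \cite{Ral,CP}, the bound \eqref{eq:main} fails for $C^\infty$ obstacles that have a nonresonant elliptic periodic ray.
\end{rem}

\end{document}
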